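# Gradient descent is optimal in dimension nine, and the sample complexity of decision-dependent optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the query complexity of finding an $\epsilon$-stationary point of a smooth function on $\mathbb R^d$, for every $d$ above an absolute constant and with no relation between $d$ and $\epsilon$. With exact derivatives it is $\Theta(\epsilon^{-2})$ for all $d\ge9$. For all $d\ge 25$, it is $\Theta(\epsilon^{-4})$ with noisy gradients and $\Theta(d^2\epsilon^{-6})$ with noisy values. We also find the minimax sample complexity of Shen and Liu's nonsmooth stochastic programs with decision-dependent uncertainty. For $d\ge25$ it is $\Theta(d^2\epsilon^{-6})$ when the regression function has a Lipschitz Jacobian, and $\Theta(d^2\epsilon^{-9/2})$ when it also has a Lipschitz second derivative.

## 1. Introduction

Shen and Liu [SL] minimize $f(x)=\mathbb E\,\varphi(x,g(x)+\zeta)$, where the cost $\varphi$ is known and the regression function $g$ must be learned from samples. How many samples are necessary? When $\varphi(x,\xi)=\xi$, this asks for the complexity of finding a stationary point from noisy function values. In applications the dimension is fixed while the accuracy improves. In that regime the complexity was unknown even without noise.

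### 1.1 Previous results

**Decision-dependent problems.** Shen and Liu obtain $\widetilde O(\epsilon^{-5})$ samples when $g$ has three bounded derivatives. For smooth objectives, Hikima and Takeda [HT] obtain $O(d^2\epsilon^{-6})$. Liu, Wan, Ye and Lui [LWYL] obtain $O(d^2\epsilon^{-9/2})$ for Hessian-Lipschitz objectives. They ask whether these rates are optimal, and leave composite and constrained problems open.

**Growing dimension.** The lower bounds $\Omega(\epsilon^{-2})$ for exact derivatives [CDHS] and $\Omega(\epsilon^{-4})$ for stochastic gradients [A+] require dimension polynomial in $1/\epsilon$. Xia and Yuan [XY] prove $\Omega(d\epsilon^{-2})$ for exact values and $\Omega(d\epsilon^{-4})$ for reusable sample functions, when $d\gtrsim\epsilon^{-2}\log(1/\epsilon)$. Zhang et al. [Z+] prove a related bound in logarithmic dimension, with queries and outputs confined to a ball.

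**Fixed dimension.** On the unit cube, gradient descent can be beaten in every fixed dimension [V, BM]. On $\mathbb R^d$, with values and gradients, $O(\log(1/\epsilon))$ queries suffice for $d=1$ [CBS], and the deterministic complexity is $\Theta(1/\epsilon)$ for $d=2$ [HZ]. Hollender and Zampetakis [HZ] pose fixed $d\ge3$ as an open problem. To my knowledge, no lower bound above $\Omega(1/\epsilon)$ was known for this oracle in any fixed dimension; see the recent tables in [ZSS]. The $\Omega(\epsilon^{-2})$ bound of [CBS] applies only to deterministic algorithms that cannot see function values.

### 1.2 New results

Let $\mathcal F_p$ be the class of functions $f:\mathbb R^d\to\mathbb R$ such that $f(0)-\inf f\le\Delta$ and $D^pf$ is $L$-Lipschitz in operator norm. We consider three oracles, with independent noise at each query:

- **D** returns $f(x)$ and all its derivatives exactly.
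- **G** returns $\nabla f(x)+N(0,\sigma^2I/d)$.
- **V** returns $f(x)+N(0,\sigma^2)$.

For each oracle, $N_{\rm D}$, $N_{\rm G}$ or $N_{\rm V}$ denotes the least number of queries with which a randomized algorithm outputs $\hat x$ satisfying $\|\nabla f(\hat x)\|\le\epsilon$ with probability at least $2/3$, for every $f\in\mathcal F_p$. Queries and outputs are unrestricted.

**Theorem 1.** Let $p\ge1$ be an integer and put $\Lambda=\Delta L^{1/p}\epsilon^{-(p+1)/p}$. There are constants $c_p,C_p>0$ such that the following hold whenever $\Lambda\ge C_p$.

- (a) If $d\ge9$, then $N_{\rm D}\ge c_p\Lambda$.
- (b) If $d\ge9$, then $N_{\rm V}\ge c_p\,d\Lambda$, even when $\sigma=0$.
- (c) If $d\ge25$, then $N_{\rm G}\ge c_p\Lambda\sigma^2/\epsilon^2$ and $N_{\rm V}\ge c_p\Lambda\, d^2\sigma^2L^{2/p}\epsilon^{-2(p+1)/p}$.

Part (a) matches the $O(\Lambda)$ bound of $p$th-order regularization [B+]. Thus gradient descent and cubic-regularized Newton are optimal already in dimension nine. For $p=1$, all three oracles are characterized in every parameter.

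**Theorem 2.** Let $p=1$, $d\ge25$ and $L\Delta/\epsilon^2\ge C$. Up to absolute constants,
$$N_{\rm D}\asymp\frac{L\Delta}{\epsilon^2},\qquad N_{\rm G}\asymp\frac{L\Delta}{\epsilon^2}\Big(1+\frac{\sigma^2}{\epsilon^2}\Big),\qquad N_{\rm V}\asymp\frac{L\Delta}{\epsilon^2}\Big(d+\frac{d^2L^2\sigma^2}{\epsilon^4}\Big).$$

Next consider the model of [SL], with its constants set to 1:

- The set $\mathcal X\ni0$ is known, closed and convex.
- The cost $\varphi$ is known, 1-Lipschitz and 1-weakly convex, meaning that $\varphi+\frac12\|\cdot\|^2$ is convex.
- The vector-valued map $g$ is unknown, and $g,Dg,\dots,D^pg$ are 1-Lipschitz on the unit neighbourhood of $\mathcal X$.
- A sample at $x$ in that neighbourhood is $\xi(x)=g(x)+\zeta$. The noise is drawn afresh from a fixed unknown law with $\mathbb E\zeta=0$ and $\mathbb E\|\zeta\|^2\le1$.
- The objective $f(x)=\mathbb E\varphi(x,\xi(x))$ satisfies $f(0)-\inf_{\mathcal X}f\le1$.

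As in [SL], a random $\hat x\in\mathcal X$ is *$\epsilon$-nearly stationary* if some random $y\in\mathcal X$ satisfies
$$\mathbb E\|\hat x-y\|\le\epsilon\quad\text{and}\quad\mathbb E\operatorname{dist}\big(0,\partial f(y)+\mathcal N_{\mathcal X}(y)\big)\le\epsilon .$$

**Theorem 3.** Let $\epsilon\le c_p$. For every $d$, an $\epsilon$-nearly stationary point can be found with $C_p(d^2\epsilon^{-3-3/p}+\epsilon^{-4})$ samples, solving only convex subproblems. For $d\ge25$, every algorithm needs $c_pd^2\epsilon^{-3-3/p}$ samples in the worst case.

The minimax rates for $p=1,2,3$ are therefore $d^2\epsilon^{-6}$, $d^2\epsilon^{-9/2}$ and $d^2\epsilon^{-4}$. The case $p=2$ is the setting of the $\widetilde O(\epsilon^{-5})$ bound of [SL].

Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line. In particular, they never depend on $d$.

## 2. The hard functions

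Write $x=(t,y)\in\mathbb R\times\mathbb R^m$, where $m=d-1$, and call $t$ *time*. As in [V, BM], we hide a descending tube in an ascending background. At time $t$ the tube has depth about $t$, so smoothness forces it to have width at least about $\sqrt t$. A single tube this wide could be followed in long jumps.

We therefore divide the depth among nested wells with flat floors. A query that misses an inner well sees no trace of it. Each outer well eventually fades and passes its depth to the well inside it, so following an outer well leads nowhere. These transfers cost only a constant factor in total time.

### 2.1 Parameters and wells

Put $r_j=10^{8(5/4)^j}$ for $j\ge-1$. Then $r_{j+1}=r_j^{5/4}$, and $r_{j+1}\ge100r_j$ for $j\ge0$. For $j\ge0$, put $\ell_j=24r_{j+1}$ and let $n_j$ be the largest power of two not exceeding $(r_j/r_0)^{32/25}$. Then $n_0=1$. Since $5/4<32/25$,
$$\sum_j\ell_j/n_j<\infty,\qquad n_{j+1}\le r_j^{8/5}=r_{j-1}^2.\tag{1}$$

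Fix smooth nonincreasing functions on $[0,\infty)$ with these properties:

- $\chi=1$ on $[0,3]$ and $\chi=0$ on $[4,\infty)$.
- $\psi=1$ on $[0,2]$, $\psi=0$ on $[5,\infty)$, $\psi'=-\frac12$ on $[3,4]$, and $|\psi'|\le1$.
- $\psi_*=0$ on $[0,2]$ and $\psi_*'=-\frac12$ on $[3,\infty)$.

A *well* with centre $z$, scale $r$, depth $A$ and weight $\gamma\in[0,1]$ is the function
$$W(y)=\gamma r\,\psi(s)+A\chi(s),\qquad s=\|y-z\|/r .$$
We call the first summand its *guard* and the second its *depth term*. Its *ball* is $\{s\le5\}$ and its *floor* is $\{s<2\}$. There is also one special well, the *root*, of the form $r\psi_*(s)+A$. Its ball is all of $\mathbb R^m$.

At each time there is a stack of wells with the root at the bottom, and we set
$$F(t,y)=t-\sum_{W\text{ in the stack at time }t}W(y).$$
Up to a final time $T$, **the depth of the top well is defined so that all the depths sum to $2t$**. Unless stated otherwise, weights equal 1 and all other parameters are constant in time.

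### 2.2 The schedule

Fix a smooth nondecreasing function $S$ with $S'\le2$ that equals 0 near $(-\infty,0]$ and 1 near $[1,\infty)$. An *operation* occupies a time interval $(t_0,t_0+\ell]$, on which we write $\lambda=S((t-t_0)/\ell)$. There are four operations.

- **Open.** Push a new ordinary well with weight $\lambda$ and with the centre and scale of the current top well. If the former top well had depth $A_0$ at time $t_0$, give it depth $A_0+2(t-t_0)(1-\lambda)$. The new well then has depth $2(t-t_0)\lambda$.
- **Resize.** Interpolate the scale of the top well to a new value, linearly in $\lambda$.
- **Move.** Interpolate the centre of the top well to a new value, linearly in $\lambda$.
- **Close.** If the second well from the top had depth $A_0$ at time $t_0$, give it depth $(1-\lambda)A_0$ and weight $1-\lambda$. Delete it at the end.

The *routine* $R_j$ starts with a top well of scale $r_j$. The well just below it, called the *host*, has scale $r_{j+1}$ and some centre $z$. The two centres are at distance at most $r_{j+1}$. Each copy of $R_j$ has its own *key* $u\in S^{m-1}$.

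The routine $R_0$ is a single Move to $z+r_1u$. For $j\ge1$, the routine $R_j$ is:

1. Open, then Resize to $r_{j-1}$.
2. Run $n_j/n_{j-1}$ copies of $R_{j-1}$.
3. Close, then Move to $z+r_{j+1}u$, then Resize to $r_j$.

The operations listed directly in $R_j$ have *level* $j$ and duration $\ell_j$. The net effect of $R_j$ is to leave a top well of scale $r_j$ centred at $z+r_{j+1}u$, with the host and all lower wells unchanged. Copies of $R_0$ are called *leaves*, so $R_j$ contains $n_j$ leaves.

Let $M$ be a power of two, and choose $J$ with $n_J\le M<n_{J+1}$. The complete schedule is as follows.

- For $t\le0$ the stack consists of the root, with centre 0 and scale $r_{J+1}$.
- From time 0, perform Open and Resize to $r_J$, both at level $J$. Then run $M/n_J$ copies of $R_J$. Let $T$ be the finishing time.
- After time $T$, only the depth of the top well changes. The total depth $2t$ is continued by a fixed smooth nondecreasing profile that is at most $2T+2$ and is constant for $t\ge T+1$.

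There are $M$ leaves in all. Because $S$ is constant near 0 and near 1, the pieces join smoothly and $F\in C^\infty$.

The duration $E_j$ of $R_j$ satisfies $E_j/n_j=E_{j-1}/n_{j-1}+5\ell_j/n_j$. By (1),
$$E_j\le Cn_j,\qquad E_{j+1}\le Cr_{j-1}^2,\qquad T\le\min(CM,E_{J+1}).\tag2$$

### 2.3 Geometry

**Lemma 4.** Consider a copy of $R_j$ with key $u$, host centre $z$ and initial top centre $z+r_{j+1}v$. At each of its times there is a number $\lambda\in[0,1]$, independent of the keys, such that the balls of all wells above the host lie in the closed ball
$$B\big(z+r_{j+1}((1-\lambda)v+\lambda u),\,6r_j\big).$$
This ball lies in the host's floor. The wells above the host have nonnegative depths, with sum at most $2\min(E_{j+1},T)$.

*Proof.* The displayed ball lies in the floor because $r_{j+1}+6r_j<2r_{j+1}$. We prove the first claim by induction. It is immediate for $j=0$.

Let $j\ge1$. Before the Move of step 3, take $\lambda=0$. Each well in question either has the initial centre and scale at most $r_j$, or lies by induction in the floor of the initial well. During that Move, take its value of $\lambda$. There is then one well above the host. It has scale $r_{j-1}$, and its centre is within $r_j$ of the displayed centre. After the Move, take $\lambda=1$.

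Finally, suppose that the Open which covered the host began at time $t_0$. When it ends, the host and the lower wells again have total depth $2t_0$. So the wells above have total depth $2(t-t_0)\le 2\min(E_{j+1},T)$. No operation makes a depth negative. ∎

Consequently, the ball of each well lies in the floor of every lower well, with one exception. During an Open and the Resize that follows it, the top two wells are concentric, and the scale of the top one is at most that of the other.

**Proposition 5.** For every choice of keys:

1. If $\|\nabla F(t,y)\|<\frac12$, then $t>T$ and $y$ lies in the ball of the top well.
2. $F(0)-\inf F\le CM$.
3. $\|\nabla F\|\le C\sqrt M$, and $\|D^kF\|\le B_k$ for each $k\ge2$, where $B_k$ depends only on $k$.

*Proof.* **Part 1.** For $t\le0$ we have $\partial_tF=-1$. During an operation of level $j$, exactly one guard varies. Its time derivative is bounded in absolute value by

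- $2r_{j+1}/\ell_j$ in Open and Close;
- $|\dot r|\,|\psi-s\psi'|\le12r_{j+1}/\ell_j$ in Resize;
- $\|\dot z\|\le6r_{j+1}/\ell_j$ in Move.

Each bound is at most $\frac12$. Let $s$ be the radial variable of the top well, and distinguish three cases.

*If $s<3$,* every depth term locally equals its depth. These sum to $2t$, so $\partial_tF\le1-2+\frac12=-\frac12$.

*If $3\le s\le4$,* only the top well and its concentric partner, if it has one, vary with $y$. Both are radially nonincreasing about the same centre. One of their guards has slope $-\frac12$: the partner's during Open, and the top well's otherwise. Hence $\|\nabla_yF\|\ge\frac12$. During the very first Open the partner is the root, and this argument covers all $s\ge3$.

*If $s>4$ and the operation is not the first Open,* the top depth term vanishes locally. During an Open, so does its partner's. All other depth terms are constant or decreasing in $t$. Hence $\partial_tF\ge\frac12$.

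Finally, for $t>T$ and $s>4$ we have $\partial_tF=1$.

**Part 2.** We have $F(0)=0$, and $F\ge0$ for $t\le0$. For $t>0$, the depth terms sum to at most $2T+2$ and the guards sum to at most $2r_{J+1}\le T$. Now apply (2).

**Part 3.** Only the top two wells can depend on $t$. For the other wells, the sets "ball minus floor" are pairwise disjoint. So at any point at most three wells have a nonzero derivative. The root has bounded derivatives of every positive order.

Consider an ordinary well that either varies in an operation of level $j$ or is static with scale $r_j$. Its current scale satisfies $r_{j-1}\le r\le\ell_j$. Its depth and $\ell_j$ are both at most
$$\bar A:=2\min(E_{j+1},T)\le C\min(r^2,M).$$
For $i\ge1$, the $i$th time derivatives of its centre and scale are $O(\ell_j^{1-i})$. Those of its weight and depth are $O(\ell_j^{-i})$ and $O(\bar A\ell_j^{-i})$ respectively.

The profiles are smooth functions of a squared norm and are supported in a ball of radius 5. Their derivatives therefore have operator norms bounded independently of $m$. The chain rule gives
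$$\|D^kW\|=O_k(\bar A/r^k).\tag3$$
This is $O_k(1)$ for $k\ge2$ and $O(\sqrt M)$ for $k=1$. These last two bounds also hold after time $T$, when the top depth has bounded derivatives and nothing else varies. ∎

## 3. Reduction to one leaf

Choose the keys independently and uniformly on $S^{m-1}$. Suppose that an algorithm makes $N$ queries to $F$ and finds a point with $\|\nabla F\|<\frac12$ with probability at least $2/3$. Put
$$\tau=N/M,\qquad b_j=40\cdot2^jn_j\tau .$$
Our goal is a lower bound on $\tau$.

### 3.1 A bottleneck

In a given run, call a copy of $R_j$ *crowded* if more than $b_j$ queries have their $t$-coordinate in its time interval. Copies of the same level have disjoint intervals. So the crowded copies of level $j$ contain at most $2^{-j}M/40$ leaves, and at most $M/20$ leaves lie in any crowded copy.

By averaging, some fixed leaf lies in no crowded copy with probability at least $0.95$. Let $I_0=(t_0,t_1]$ be its interval and $u$ its key. Let $I_j$ be the interval of the copy of $R_j$ containing it, and put $I_{J+1}=\mathbb R$.

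Modify the algorithm so that any query that would exceed the budget $b_j$ of some $I_j$ is replaced by a query at $(-1,0)$. Note that $b_{J+1}\ge N$. Call $u$, and all keys whose Move comes later, the *hidden keys* $U$. By averaging again, we can fix the other keys and the algorithm's random seed so that the following holds.

> **(∗)** A deterministic algorithm succeeds with probability greater than $0.6$ over $U$ and the oracle noise. On every transcript, it makes at most $b_j$ queries in $I_j$, for each $0\le j\le J+1$.

### 3.2 Everything after the bottleneck is hidden

Call the wells below the top during $I_0$ *old*, and call all other wells after time $t_1$ *new*. An old well never becomes the top well again. It stays unchanged until it is closed, so it does not depend on $U$.

Define $F^\circ$ to equal $F$ for $t\le t_1$, and to be $F$ with the new wells omitted for $t>t_1$. At $t=t_1$, its derivatives are by convention those of $F$. The *fake oracle* answers according to $F^\circ$. Its answers depend on $U$ only through $u$, and only when $t\in I_0$.

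Put $\rho_j=12r_j/r_{j+1}=12r_j^{-1/4}$, so that $\rho_j\le\rho_0=0.12$.

**Lemma 6.** There is a set $Z=Z(U)\subset\{t>t_1\}$ that contains every successful output, and outside which $F$ and $F^\circ$ agree together with all derivatives. Moreover, if $x=(t,y)$ has $t>t_1$ and $t\in I_{j+1}\setminus I_j$, then:

1. The event $x\in Z$ implies $\|v-w\|\le\rho_j$. Here $v$ is a hidden key whose index depends only on $t$, and $w$ depends only on $x$ and the other keys.
2. $|F(x)-F^\circ(x)|+\|\nabla F(x)-\nabla F^\circ(x)\|\le Cr_j^2$.

*Proof.* For each such $t$ we give a closed ball that contains the balls of all new wells, and we take it as the slice of $Z$. It suffices that its centre have the form $w'+\alpha v$, where $w'$ does not involve $v$, and that its radius be at most $\rho_j\alpha$. There are four cases.

- *The time lies in a later copy of $R_j$.* Use the ball of Lemma 4, of radius $6r_j$. Its centre involves the keys of this copy and of the preceding copy. Both are hidden, and one has coefficient at least $r_{j+1}/2$.
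- *The time lies in the Close or Move of step 3 of $I_{j+1}$.* There is one new well, of scale $r_j$. Its centre is $(1-\lambda)(z+r_{j+1}v)+\lambda(z'+r_{j+2}v')$, where $z,z'$ are centres of old wells and $v,v'$ are hidden keys. Again one coefficient is at least $r_{j+1}/2$.
- *The time lies in the final Resize of $I_{j+1}$.* Use $B(z'+r_{j+2}v',5r_{j+1})$.
- *We have $j=J$ and $t>T$.* Use $B(r_{J+1}v,5r_J)$, where $v$ is the last key.

By Proposition 5, $Z$ contains all successful outputs. For part 2, the new wells have total depth at most $2E_{j+2}+2\le Cr_j^2$, and their guards sum to at most $Cr_{j+1}$. At most three of them have a nonzero gradient, and (3) bounds each gradient by $Cr_j^2$. ∎

For $v$ uniform on $S^{k-1}$, any point $w$, and $0<\rho<1$,
$$\Pr(\|v-w\|\le\rho)\le\rho^{k-1}.\tag4$$
Indeed, the event is empty if $w=0$. Otherwise it forces $v$ to lie within $\rho$ of the line $\mathbb Rw$. The squared distance to this line has density proportional to $a^{(k-3)/2}(1-a)^{-1/2}$ on $[0,1]$, and the substitution $a=\rho^2a'$ gives (4).

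Finally, (1) gives $b_{j+1}\le80\cdot2^jr_j^{8/5}\tau$. Since $7/4>8/5$ and $23/4>8/5+4$,
$$\sum_jb_{j+1}\rho_j^{7}\le C\tau,\qquad\sum_jb_{j+1}r_j^4\rho_j^{23}\le C\tau.\tag5$$

## 4. Proof of Theorem 1

### 4.1 Exact derivatives

Let $m\ge8$, and suppose that $\tau<1/40$. Then $b_0<1$, so no query lies in $I_0$. The run against the fake oracle is therefore independent of $U$.

The true run coincides with the fake run unless one of the fake run's queries lies in $Z$. So success requires that a query or the output of the fake run lie in $Z$. By (∗), Lemma 6, (4) and (5),
$$0.6<\rho_0^7+\sum_jb_{j+1}\rho_j^7\le0.12^7+C\tau.$$
Hence $\tau\ge c$.

### 4.2 Exact values

Let $m\ge8$ and $k=\lfloor m/10\rfloor$, so that $m-k\ge8$. Suppose that $40\tau\le m/10$. Then at most $k$ queries lie in $I_0$.

At such a query, $F$ depends on $u$ only through $\|w-\lambda r_1u\|$, where $w$ and $\lambda$ are known. Since $\|u\|=1$, the answer is determined by the single linear measurement $\langle w,u\rangle$. (A reduction to linear measurements also appears in [XY].) After orthonormalizing and padding, the fake run is determined by $k$ adaptively chosen orthonormal measurements of $u$.

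By rotation invariance and induction, these measurements have the law of the first $k$ coordinates of $u$. Conditionally on them, the remaining component of $u$ is uniform on a sphere of some radius $\kappa$ in an $(m-k)$-dimensional subspace. Since $\mathbb E(1-\kappa^2)=k/m\le1/10$, Markov's inequality gives $\Pr(\kappa<\frac12)\le2/15$.

When $\kappa\ge\frac12$, (4) bounds the conditional probability of the event in Lemma 6(1) by $(2\rho_j)^{m-k-1}$, whichever hidden key is involved. Arguing as in §4.1,
$$0.6<\tfrac2{15}+0.24^7+C\tau\,(0.24)^{m-k-8}\le0.14+C\tau/m.$$
Hence $\tau\ge cd$.

### 4.3 Noisy oracles

Let $d\ge25$. Each answer has the form $\mu(x)+N(0,\varsigma^2I)$, with the following notation:

- For G, put $\mu=\nabla F$, $\varsigma^2=\sigma^2/d$ and $\beta=\sigma^2$.
- For V, put $\mu=F$, $\varsigma^2=\sigma^2$ and $\beta=d^2\sigma^2$.

In both cases $\varsigma^{-2}\le d^2/\beta$. We show that $\theta:=\tau/\beta$ is at least an absolute constant.

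Let $\mu^\circ$ be the mean of the fake oracle, and let $\omega=(Y_1,\dots,Y_N)$ be the sequence of answers. It determines the queries $x_i$ and the output $\hat x$. Let $\mathbb P$ and $\mathbb Q$ be the laws of $(U,\omega)$ under the true and fake oracles.

**Step 1: the fake transcript carries little information.** During $I_0$, the top well has scale $r_0$ and depth at most $2E_1$. Its centre is affine in $u$, with coefficient at most $r_1$. So $\partial_u\mu^\circ(x)$ has operator norm at most $C$, and it vanishes unless $t\in I_0$. For both oracles this gives
$$\|\partial_u\mu^\circ(x)\|_F^2/\varsigma^2\le Cd^2/\beta .$$

Let $q(\omega\mid u)$ be the density of the fake transcript. Its score is a sum of martingale differences:
$$\nabla_u\log q=\varsigma^{-2}\sum_i\partial_u\mu^\circ(x_i)^\top\big(Y_i-\mu^\circ(x_i)\big).$$
Therefore $\mathbb E_{\mathbb Q}\|\nabla_u\log q\|^2\le Cb_0d^2/\beta\le C\theta d^2$.

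The logarithmic Sobolev inequality on $S^{m-1}$ [MW] states that, for positive smooth $q$ and the uniform measure,
$$\mathbb E[q\log q]-\mathbb Eq\,\log\mathbb Eq\le\frac1{2(m-1)}\,\mathbb E\frac{\|\nabla q\|^2}{q}.$$
Apply it to $q(\omega\mid\cdot)$ and integrate over $\omega$. This bounds the mutual information:
$$I_{\mathbb Q}(U;\omega)=I_{\mathbb Q}(u;\omega)\le C\theta d.\tag6$$

**Step 2: the fake run rarely meets the new wells.** Define
$$\Sigma=\varsigma^{-2}\sum_i\|\mu(x_i)-\mu^\circ(x_i)\|^2,\qquad\mathcal E=\{\Sigma>\tfrac1{25}\}\cup\{\hat x\in Z\}.$$
Let $\mathbb Q'$ be the product of the two marginals of $\mathbb Q$. Under $\mathbb Q'$ the queries are independent of $U$, and they still obey the budgets. By Lemma 6, (4) and (5), using $m-1\ge23$,
$$\mathbb E_{\mathbb Q'}\Sigma\le\frac{Cd^2}\beta\sum_jb_{j+1}r_j^4\rho_j^{m-1}\le C\theta d^2\rho_0^{m-1}.$$
If $\theta$ is below a small absolute constant, Markov's inequality gives
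$$\mathbb Q'(\mathcal E)\le(1+C\theta d^2)\,0.12^{d-2}\le d^2\,0.12^{d-2}\le e^{-d}.$$

Data processing for relative entropy gives $\mathbb Q(\mathcal E)\log(1/\mathbb Q'(\mathcal E))\le I_{\mathbb Q}(U;\omega)+\log2$. By (6), for small $\theta$,
$$\mathbb Q(\mathcal E)\le C\theta+(\log2)/25\le0.1.$$

**Step 3: transfer to the true oracle.** Consider a hybrid oracle. It answers truthfully as long as the partial sum of $\Sigma$, including the current query, is at most $1/25$. Afterwards it gives fake answers. Call its law $\mathbb H$.

The chain rule for Gaussian observations gives $\mathrm{KL}(\mathbb H\|\mathbb Q)\le1/50$. By Pinsker's inequality, $\mathbb H(\mathcal E)\le\mathbb Q(\mathcal E)+0.1\le0.2$. The laws $\mathbb P$ and $\mathbb H$ have the same density on $\mathcal E^c$, so $\mathbb P(\mathcal E)\le0.2$.

Success implies $\mathcal E$, which contradicts (∗). Hence $\tau\ge c\beta$.

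### 4.4 Scaling

Put $h=(4B_{p+1}\epsilon/L)^{1/p}$ and
$$f(x)=4\epsilon h\,F(x/h).\tag7$$
Let $M$ be the largest power of two not exceeding $c\Delta/(\epsilon h)$. It exists when $\Lambda\ge C_p$, and $M\asymp_p\Lambda$.

By Proposition 5, $f\in\mathcal F_p$. Also, $\|\nabla f(x)\|\le\epsilon$ implies $\|\nabla F(x/h)\|\le\frac14$. Noise level $\sigma$ for $f$ corresponds to noise level $\sigma/(4\epsilon)$ for $\nabla F$ and $\sigma/(4\epsilon h)$ for $F$. Substituting the bounds of §§4.1–4.3 into $N=\tau M$ proves Theorem 1. ∎

## 5. Proof of Theorem 2

The lower bounds follow from Theorem 1, since an exact oracle can simulate a noisy one. The upper bounds for D and G are those of gradient descent and stochastic gradient descent [GL].

For V we use standard spherical smoothing [FKM]. Let $h=\epsilon/(2L)$ and $f_h(x)=\mathbb Ef(x+hw)$, with $w$ uniform in the unit ball. Then $f_h$ has an $L$-Lipschitz gradient, $|f_h-f|\le Lh^2/2$, and $\|\nabla f_h-\nabla f\|\le\epsilon/2$.

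Take $e$ uniform on the unit sphere, and let $Y_\pm$ be the answers at $x\pm he$. The estimator $\frac d{2h}(Y_+-Y_-)e$ has mean $\nabla f_h(x)$. The function $e\mapsto f(x+he)-f(x-he)$ is odd and $2h(\|\nabla f_h(x)\|+\epsilon)$-Lipschitz. By the Poincaré inequality on the sphere, the estimator has second moment at most
$$Cd\big(\|\nabla f_h(x)\|^2+\epsilon^2\big)+Cd^2L^2\sigma^2/\epsilon^2 .$$

Averaging $O(d+d^2L^2\sigma^2/\epsilon^4)$ copies reduces the variance to at most $\frac12\|\nabla f_h(x)\|^2+\epsilon^2/1000$. A step of size $1/L$ then decreases $f_h$ in expectation by at least $(\|\nabla f_h(x)\|^2-\epsilon^2/500)/(4L)$. After $O(L\Delta/\epsilon^2)$ steps, a uniformly chosen iterate satisfies $\mathbb E\|\nabla f_h\|^2\le\epsilon^2/100$. Markov's inequality completes the proof. ∎

## 6. Proof of Theorem 3

In this section, constants may depend on $p$.

### 6.1 Lower bound

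Take $\mathcal X=\mathbb R^d$, $\varphi(x,\xi)=\xi$ and $\zeta\sim N(0,1)$. Let $g=f$ be the function (7), with accuracy $6\epsilon$, with $L=1$, and with $\Delta$ a small constant.

By Proposition 5, $\|\nabla f\|\le C\epsilon\sqrt M\le C\sqrt\Delta\le1$. For $2\le k\le p$ and small $\epsilon$, we also have $\|D^kf\|\le C\epsilon^{1-(k-1)/p}\le1$. So the instance belongs to the model.

An $\epsilon$-nearly stationary point satisfies $\mathbb E\|\nabla f(\hat x)\|\le2\epsilon$. It is therefore $6\epsilon$-stationary with probability at least $2/3$. The proof of Theorem 1(c) now gives $N\ge cd^2\epsilon^{-3(p+1)/p}$.

### 6.2 Upper bound

We use the prox-linear model of [SL] with a trust region. Instead of re-estimating the Jacobian at each step, we update it recursively, in the manner of [FLLZ].

Put $h=\epsilon^{1/p}$. The algorithm starts at $x_0=0$ and takes $K=\lceil\epsilon^{-2}\rceil$ steps, each of length at most $\epsilon$. All samples lie within distance $2ph<1$ of $\mathcal X$.

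**Estimating the Jacobian.** Let $\pi_0,\dots,\pi_p$ be the Lagrange basis polynomials for the nodes $0,\dots,p$. With $e$ uniform on the unit sphere, set
$$G(x)=\frac dh\sum_{i=0}^p\pi_i'(0)\,\xi(x+ihe)\,e^\top .$$
By the divergence theorem, $\mathbb EG(x)=\sum_i i\,\pi_i'(0)\,\mathbb E\,Dg(x+ihw)$, with $w$ uniform in the unit ball. For $0\le k\le p$ we have $\sum_i\pi_i'(0)i^k=\mathbf 1_{k=1}$. Taylor expansion of $Dg$ to degree $p-1$ gives the first bound below. The identity $\sum_i\pi_i'(0)=0$ and the Lipschitz property of $g$ give the second:
$$\|\mathbb EG(x)-Dg(x)\|\le Ch^p=C\epsilon,\qquad\mathbb E\|G(x)\|_F^2\le Cd^2/h^2.\tag8$$

For a step $\alpha hv$ with $\|v\|=1$ and $0\le\alpha\le1$, set
$$H=\sum_{i=0}^p\big(\pi_i(\alpha)-\pi_i(0)\big)\,G(x+ihv).$$
The coefficients are $O(\alpha)$. The map $a\mapsto Dg(x+ahv)$ is a polynomial of degree at most $p-1$ plus a remainder of norm at most $(ah)^p$. Interpolation is exact on the polynomial part, so (8) gives
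$$\big\|\mathbb EH-\big(Dg(x+\alpha hv)-Dg(x)\big)\big\|\le C\alpha\epsilon,\qquad\mathbb E\|H\|_F^2\le C\alpha^2d^2/h^2.\tag9$$

Divide the steps into epochs of length $n=\lceil h/\epsilon\rceil$, and put $b=\lceil d^2/(h\epsilon)^2\rceil$. At the start of an epoch, estimate $Dg(x_k)$ by the average of $b$ copies of $G(x_k)$. After each step within the epoch, add the average of $\lceil b/n\rceil$ fresh copies of $H$.

Each step has $\alpha\le\epsilon/h\le2/n$. By (8) and (9), the conditional biases within an epoch sum to at most $C\epsilon$. The centred errors form a martingale whose second moment is at most
$$\frac{Cd^2}{h^2b}+n\cdot\frac{Cd^2}{n^2h^2}\cdot\frac nb\le C\epsilon^2 .$$

If the estimate has operator norm above 1, rescale it to norm 1 for use in the current step. This at most doubles the error, because $\|Dg\|\le1$. Call the result $\widehat G_k$. Then $\delta_k:=\|\widehat G_k-Dg(x_k)\|$ satisfies $\mathbb E\delta_k\le C\epsilon$.

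**The step.** Draw $K$ fresh samples $\eta_i$ at $x_k$. Let $x_{k+1}$ minimize
$$\frac1K\sum_{i=1}^K\Big[\varphi\big(x,\eta_i+\widehat G_k(x-x_k)\big)+\tfrac32\|x-x_k\|^2\Big]$$
over $\mathcal X_k=\mathcal X\cap B(x_k,\epsilon)$.

On $\mathcal X_k$, each summand is 1-strongly convex and 5-Lipschitz. Its expectation over $\eta_i$ differs from $f(x)$ by at most $\epsilon\delta_k+2\epsilon^2$. The empirical minimizer of $K$ i.i.d. losses that are 1-strongly convex and $\Gamma$-Lipschitz has expected excess risk at most $4\Gamma^2/K$ [SSSS]. Hence, conditionally on $x_k$ and $\widehat G_k$,
$$\mathbb Ef(x_{k+1})\le\min_{\mathcal X_k}f+2\epsilon\delta_k+C\epsilon^2.\tag{10}$$

**Descent.** By [SL, Proposition 2], $f$ is 5-weakly convex. So $\Phi=f+3\|\cdot-x_k\|^2$ is 1-strongly convex. Let $y_k$ minimize $\Phi$ over $\mathcal X$, and put $D_k=\|y_k-x_k\|$. Then
$$\Phi(y_k)\le f(x_k)-\tfrac12D_k^2,\qquad\operatorname{dist}\big(0,\partial f(y_k)+\mathcal N_{\mathcal X}(y_k)\big)\le6D_k .$$
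Move a distance $\min(D_k,\epsilon)$ from $x_k$ towards $y_k$. Convexity of $\Phi$ gives
$$\min_{\mathcal X_k}f\le f(x_k)-\tfrac12\min(D_k^2,\epsilon D_k)\le f(x_k)-\tfrac12(\epsilon D_k-\epsilon^2).$$

Insert this into (10), take expectations and sum over $k$. We obtain
$$\frac\epsilon2\sum_{k<K}\mathbb ED_k\le1+CK\epsilon^2 .$$
So a uniformly chosen iterate is $C\epsilon$-nearly stationary.

**Sample count.** There are $O(1/(h\epsilon))$ epochs, and each uses $O(b)$ samples for the Jacobian. The steps use $K^2$ further samples. The total is
$$O\big(d^2(h\epsilon)^{-3}+\epsilon^{-4}\big)=O\big(d^2\epsilon^{-3-3/p}+\epsilon^{-4}\big).$$
Replacing $\epsilon$ by $\epsilon/C$ completes the proof. ∎

When $\varphi(x,\xi)=\xi$, the step does not depend on the $\eta_i$, so the term $\epsilon^{-4}$ disappears. In that case the upper and lower bounds match for every $p$.

## 7. Scope

The thresholds 9 and 25 are not optimized, and neither are the absolute constants, which are very large. For exact derivatives, the dimensions $3\le d\le8$ remain open.

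The hard functions extend over a distance of order $\Delta/\epsilon$, so the lower bounds do not apply to a fixed bounded domain. Some such restriction is necessary: on the unit cube, $O_d(\epsilon^{-2d/(d+2)})$ exact queries suffice [V].
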